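\documentclass[reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title[Harmonic functions of linear growth]{Harmonic functions of linear growth on a group of superpolynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Cayley graph of superpolynomial growth on which the harmonic functions of at most linear growth form a two-dimensional space. This disproves the converse of Kleiner's theorem conjectured by Meyerovitch and Yadin.
\end{abstract}

\maketitle

\section{Introduction}

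This paper asks whether the harmonic functions of a group determine its growth. Given a Cayley graph of a group $G$, let $\HF_k(G)$ be the space of harmonic functions with $|u(g)|\le C(1+|g|)^k$. Kleiner's proof of Gromov's theorem \cite{Kleiner, ST} rests on two facts. The first is that an infinite group carries a non-constant Lipschitz harmonic function, so that $\dim\HF_1\ge 2$. Amir, Blachar, Gerasimova and Kozma \cite{ABGK} extended this to vertex-transitive graphs. The second is that polynomial growth makes every $\HF_k$ finite dimensional.

Meyerovitch and Yadin \cite[Conjecture 1.1]{MY} conjectured the converse of the second fact: if $\dim\HF_k(G)<\infty$ for some $k\ge1$, then $G$ has polynomial growth. See \cite{BDKY} for related questions. They proved this for virtually solvable groups and for linear groups, and Perl and Yadin \cite{PY} proved the analogue for connected groups. In general, a finite-dimensional $\HF_k$ is known to consist of functions that are polynomials on a subgroup of finite index \cite{MPTY}. The space of all harmonic functions is finite dimensional only for virtually cyclic groups \cite{Tointon}.

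We show that the conjecture is false, even when the dimension is as small as it can be.

\begin{thm}\label{t:main}
There is a group $G$ of superpolynomial growth, generated by an element $t$ and two involutions $\alpha,\beta$, and a homomorphism $\chi\colon G\to\Z$, such that on the corresponding Cayley graph
$$\HF_1(G)=\{c+c'\chi : c,c'\in\R\}.$$
\end{thm}

Meyerovitch and Yadin also conjectured that $\dim\HF_1<\infty$ forces the random walk to be diffusive, and that all the spaces $\HF_k$ are finite dimensional once one of them is \cite[Conjectures 2.1 and 2.2]{MY}. Both statements fail as well.

\begin{thm}\label{t:second}
The group in Theorem~\ref{t:main} can be chosen so that $\dim\HF_2(G)=\infty$ and the lazy random walk $(g_n)$ satisfies $\limsup_n \log\E|g_n|/\log n\ge 3/4$.
\end{thm}

We do not decide whether $\dim\HF_k<\infty$ for some $k\ge2$, or for all $k$, implies polynomial growth. We also treat only one generating set.

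The group $G$ is a limit of virtually metabelian groups, each of which has an infinite-dimensional $\HF_1$ by \cite{MY}. Building a group as a limit of such groups through wreath recursions goes back to Grigorchuk \cite{Grigorchuk}. The way we use alternating groups is familiar from Segal \cite{Segal} and Wilson \cite{Wilson}.

\section{Proof of Theorem \ref{t:main}}

We first fix the setting.

\begin{defn}
Let $F=\langle t,\alpha,\beta\mid\alpha^2=\beta^2=1\rangle$ and $D=\langle\alpha,\beta\rangle$, and define $\chi\colon F\to\Z$ by $\chi(t)=1$, $\chi(D)=0$. A set with a right action of $F$ is a $4$-regular graph, possibly with loops and multiple edges, with Laplacian
$$\Delta f(\omega)=\sum_{s\in\{t,t^{-1},\alpha,\beta\}}\big(f(\omega)-f(\omega s)\big).$$
We call $f$ harmonic if $\Delta f=0$. The lazy walk has kernel $P=I-\Delta/8$. An automorphism is a bijection $T$ commuting with $F$, and we write $Tf=f\circ T$.

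For a quotient $M$ of $F$, put $\partial_hu(g)=u(hg)-u(g)$. Let $V(M)$ be the set of harmonic functions on $M$ with $|u(g)|\le|g|$ for all $g$. Two quotients are $r$-close if they have the same relations of length at most $r$, and $M_n\to M$ means that they are eventually $r$-close for every $r$.
\end{defn}

We regard $V(M)$ as a subset of the compact set $V(F)\subset\R^F$. If $M_n\to M$, then pointwise limits of functions in $V(M_n)$ lie in $V(M)$.

Our basic group is $K=\Z\wr D=A\rtimes D$. Here $A=\Z[D]$ is the group of \emph{lamps}, with basis $(e_d)_{d\in D}$, and $t=e_1$. As a quotient of $F$, it is defined by the relations $[t,dtd^{-1}]=1$ for $d\in D$. Put
$$N=\ker\chi\le K,\qquad \Lambda=A\cap N,\qquad N_0=[N,N].$$
The group $N$ is generated by the involutions $\alpha,\beta,t\alpha t^{-1},t\beta t^{-1}$. So $N_0$ has finite index in $N$ and contains $2\Lambda$.

\begin{defn}
A wreath action on a finite set $X$ of sites is an action of $F$ on $\Omega_X=X\times K$ of the form $(x,k)g=(xg,kg_x)$, whose sections $g_x\in K$ satisfy
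$$\alpha_x,\beta_x\in\{1,\alpha,\beta\},\qquad t_x\in A,\qquad\chi(t_x)=1,\qquad t_{xt}=t_x.$$
Let $M_X$ be the image of $F$ in the permutations of $\Omega_X$. We call $\hat x=(x,1)$ a particle, and $\hat xg$ its position at $g$. For $k\in K$, let $k^{(x)}$ be the permutation that fixes all sites and has section $k$ at $x$ and trivial sections elsewhere. The action is admissible if:
\begin{enumerate}
\item[(A1)] it is transitive on $\Omega_X$;
\item[(A2)] $n^{(x)}\in M_X$ for all $n\in N_0$ and $x\in X$;
\item[(A3)] for $x\ne x'$, some element of $M_X$ sends $\hat x$ to $(x,\alpha)$ and fixes $\hat x'$.
\end{enumerate}
\end{defn}

The group $K$ acts on $\Omega_X$ from the left by automorphisms. Multiplying $g$ on the left by $k^{(x)}$ translates the position $\hat xg$ by $k$ and moves no other particle. The one-point action, with $M_X=K$, is admissible. For admissible $X$ we set
\begin{align*}
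V_0(X)&=V(M_X),\\
V_1(X)&=\{u\in V_0(X):\partial_{b^{(x)}}u\text{ is constant for all }b\in6\Lambda,\ x\in X\},\\
V_2(X)&=\{u\in V_0(X):u(g\alpha)=u(g\beta)=u(g)\text{ for all }g\},\\
V_3(X)&=\{c\chi:|c|\le1\}.
\end{align*}
The theorem will follow from the next statement.

\begin{prop}\label{p:steps}
Let $X$ be admissible and $i\in\{1,2,3\}$. There are admissible $X_n$ with $M_{X_n}\to M_X$ such that every subsequential limit of functions $u_n\in V_{i-1}(X_n)$ lies in $V_i(X)$.
\end{prop}

Before the details, here is the idea. A harmonic function of linear growth on $M_X$ behaves like a sum of functions of single particles. Any fixed set of particles can be collected at a fixed cost and then moved together. Hence the sum of the largest slopes of these functions is bounded. In each of the three steps we refine $X$ so that an unwanted derivative becomes much smaller than the largest slope.

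\subsection{Random walk lemmas}

Let $T_1,\dots,T_q$ be commuting automorphisms of a transitive $F$-set $\Gamma$. Let $Z_1,\dots,Z_q$ be subsets invariant under all of them, with $\dist(\omega,T_i\omega)\le k$ on $Z_i$. Consider the walk $(\omega_n)$ with kernel $P^k$. A step from $\omega\in\bigcup Z_i$ can be sampled as follows, where $i$ is the least index with $\omega\in Z_i$. With probability $8^{-k}$ make a \emph{coin step}, to $\omega$ or $T_i\omega$ according to a fair coin. Otherwise use the rest of the kernel.

\begin{lem}\label{l:coin}
Let $\sigma$ be a stopping time with exponential tails that depends only on the orbits of the $\omega_n$ under $\langle T_1,\dots,T_q\rangle$. Let $\nu$ be the number of coin steps before $\sigma$. If $f$ is harmonic of linear growth, then
$$\Big|\prod_i(T_i-1)^mf(\omega_0)\Big|\le C_{m,q}\,\E\Big[(1+\nu)^{-m/2}\max_{\|j\|_\infty\le\nu+m}|f(T_1^{j_1}\cdots T_q^{j_q}\omega_\sigma)|\Big].$$
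In particular, $\prod_i(T_i-1)^3f=0$ if $\bigcup Z_i=\Gamma$.
\end{lem}

\begin{proof}
Apply optional stopping to $\prod(T_i-1)^mf$ and condition on everything except the results of the coins. Then $\omega_\sigma$ is a fixed point moved by $\prod T_i^{B_i}$, where the $B_i$ are independent binomials with $\nu_i$ trials and $\sum\nu_i=\nu$. Now sum by parts. The $m$-th difference of the binomial law has $\ell^1$ norm at most $C_m(1+\nu_i)^{-m/2}$, which gives the inequality. For the last claim take $\sigma=n\to\infty$. Then $\nu$ is of order $n$ and the maximum is $O(n)$.
\end{proof}

We use two standard electrical facts, see \cite[Chapters 2 and 9]{LP}. On a recurrent graph, a finitely supported function $\rho$ with sum zero is the Laplacian of a bounded potential, whose gradient is at most $\|\rho\|_1$. Also,
\begin{equation}\label{e:hit}
\PP_\omega(\text{hit }B\text{ before }Z)\le \mathcal R(\omega\leftrightarrow Z)/\mathcal R(B\leftrightarrow Z),
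\end{equation}
where $\mathcal R$ is effective resistance. The next lemma is the usual Saint-Venant estimate. The flux of $f$ through a set of directed edges is the sum of its increments along them.

\begin{lem}\label{l:strip}
Let $U_1\subset\dots\subset U_n$ be finite vertex sets in a graph of bounded degree, and let $f$ be harmonic on $U_n$. Suppose that the edges leaving each $U_i$ split into at most $k$ groups, and that $f$ has zero flux through each group. Suppose that each group lies in a connected set of at most $k$ edges, contained in $U_{i+1}\setminus U_{i-1}$ when $1<i<n$. Then the gradient of $f$ on $U_1$ is at most $Ce^{-cn}$ times its maximum on the sets for $i=n$. The constants depend only on $k$ and the degree.
\end{lem}

\begin{proof}
Let $\mathcal E_i$ be the Dirichlet energy of $f$ in $U_i$. Green's formula bounds $\mathcal E_i$ by a sum over the edges leaving $U_i$, in which we may subtract a constant from $f$ on each group. So $\mathcal E_i$ is at most $C$ times the energy on the connecting sets. This bounds $\mathcal E_n$ and gives $\mathcal E_i\le C(\mathcal E_{i+1}-\mathcal E_{i-1})$. Now iterate.
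\end{proof}

A \emph{strip} is a connected locally finite graph with a free cocompact action of $\Z$. For admissible $X$, the graph $A\backslash\Omega_X=X\times D$ is a strip. A strip has a harmonic coordinate, which differs from the position along the strip by a bounded amount and has non-zero flux. By Lemma~\ref{l:strip}, a harmonic function of linear growth on a half-strip is a multiple of this coordinate plus a bounded function. We call the multiple its \emph{slope}.

\begin{lem}\label{l:speed}
Let $X$ be admissible, and let $(g_n)$ be the lazy walk on $M_X$.
\begin{enumerate}
\item[(a)] $\PP(|g_n|>n^{0.8})$ decays faster than any power of $n$, and bounded harmonic functions on $M_X$ are constant.
\item[(b)] Let $u$ be harmonic of linear growth. If $\partial_h^mu=0$, then $\partial_hu$ is constant. If $h,h'$ commute and $\partial_h^m\partial_{h'}^mu=0$, then $\partial_h\partial_{h'}u=0$.
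\end{enumerate}
\end{lem}

\begin{proof}
We use the Varopoulos--Carne bound $P^n(\omega,\omega')\le2e^{-\dist(\omega,\omega')^2/2n}$ \cite[Chapter 13]{LP}. On the strip $X\times D$, it shows that every particle stays within distance $n^{0.55}$ up to time $n$, outside an event of superpolynomially small probability. Then $g_n$ lies in a fixed set of size at most $\exp(Cn^{0.56})$. The same bound on $M_X$ now gives the first claim. Zero speed implies the Liouville property \cite{KV}.

For (b), $j\mapsto u(h^jg)$ is a polynomial of linear growth. So it is affine, with slope at most $C|h|$. Thus $\partial_hu$ is bounded, and hence constant. Applying this twice shows that $\partial_h\partial_{h'}u$ is a constant $c$. Then $u(h^jh'^j)-u(h^j)-u(h'^j)+u(1)=cj^2$, so $c=0$.
\end{proof}

\begin{lem}\label{l:add}
Let $X$ be admissible, let $u$ be harmonic of linear growth on $M=M_X$, and let $n\in N_0$. Then $\partial_{n^{(x)}}u(g)$ depends only on the position $\hat xg$.
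\end{lem}

\begin{proof}
Put $\Lambda_0=\Lambda\cap N_0$. We first show that
\begin{equation}\label{e:twolamps}
\partial_{a^{(x)}}\partial_{a'^{(x')}}u=0\qquad(a,a'\in\Lambda_0,\ x\ne x').
\end{equation}
Identify the Cayley graph of $D$ with $\Z$, so that left multiplication by $\alpha$ is $z\mapsto1-z$. Let $z_x(g)$ be the $D$-coordinate of $g_x$. If $z_x(g)=0$ then $g^{-1}a^{(x)}g=a^{(xg)}$. So Lemma~\ref{l:coin} applies to the left multiplications by $a^{(x)}$ and $a'^{(x')}$, with the sets $\{z_x=0\}$ and $\{z_{x'}=0\}$. We take a deterministic time $\sigma$ and claim that
\begin{equation}\label{e:quadrant}
\PP(\nu<\sigma^{1/400})\le C\sigma^{-0.9}.
\end{equation}

The two particles perform a symmetric walk on their orbit in $(X\times D)^2$. By (A2) this is a connected $\Z^2$-periodic graph. Hence $(z_x,z_{x'})$ satisfies the invariance principle, uniformly in the starting point. By (A3) the two coordinates of the limit are uncorrelated, and so independent. Started in the square of radius $r$, the limit reaches radius $Lr/2$ without crossing an axis with probability $O(L^{-2})$.

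On the other hand, start with $|z_x|\le k$. By gambler's ruin, the probability of reaching $|z_x|\ge\sqrt r$ before making a coin step from $\{z_x=0\}$ is $O(r^{-1/2})$. The same holds for $x'$. So after crossing an axis, the walk makes $r^{1/4}$ coin steps before that coordinate reaches $\sqrt r$, except with probability $O(r^{-1/4})$.

Fix a large $L$. For large $r$, it follows that the probability of going from radius $r$ to radius $Lr$ with fewer than $r^{1/4}$ coin steps is at most $L^{-1.9}$. Multiply these bounds over the scales from $\sigma^{0.01}$ to $\sigma^{0.49}$. The walk leaves the last square by time $\sigma$, except with superpolynomially small probability. This proves \eqref{e:quadrant}.

With $m=1000$, the right side in Lemma~\ref{l:coin} is at most $C\,\E[(1+\nu)^{1-m/2}(1+|\omega_\sigma|)]$. By \eqref{e:quadrant} and Lemma~\ref{l:speed}(a) this is $O(\sigma^{-0.1})$. Letting $\sigma\to\infty$ and using Lemma~\ref{l:speed}(b) gives \eqref{e:twolamps}.

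For the remaining elements we use the following consequence of Lemmas~\ref{l:coin} and~\ref{l:speed}(b). Suppose that $\partial_hu$ is left invariant under a subgroup $H$. Suppose that $h'$ commutes with $h$, normalizes $H$, and acts on $H\backslash M$ with bounded displacement. Then $\partial_{h'}\partial_hu=0$. We apply this three times, noting that elements of $N_0$ have finite conjugacy classes in $K/\Lambda_0$.

First take $h=a^{(x)}$, $H=\Lambda_0^{(x')}$ and $h'=n'^{(x')}$ with $n'\in N_0$. Next take $h=n'^{(x')}$, $H=\Lambda_0^{(x)}$ and $h'=n^{(x)}$. This shows that $\partial_{n^{(x)}}u$ is invariant under $H=\prod_{x'\ne x}N_0^{(x')}$. Finally, this $H$ is a normal subgroup of finite index in the stabilizer of $\hat x$, and the pair has only finitely many conjugates in $M$. So we may take $h=n^{(x)}$ and any $h'$ in the stabilizer.
\end{proof}

\subsection{Refining an action}

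A \emph{line} is a path whose edges are labelled alternately by $\alpha$ and $\beta$. Each endpoint is fixed by the missing letter, so $D$ acts on the line. We build wreath actions from disjoint unions of lines. All sections of $\alpha$ and $\beta$ are trivial, except at certain endpoints called \emph{ports}, where the letter $s$ fixing the endpoint has section $s$. The sites moved by $t$ are called \emph{crossings}.

Put $\sigma_e=(\alpha\beta)^e\alpha$. A \emph{control of size $e$} is a cycle $(c,c',c'')$ of $t$, where $c'$ and $c''$ lie on two extra lines with no ports and no other crossings. We require $c'$ and $c''$ to be at distances $e$ and $e+1$ from an endpoint, in the direction of $\alpha$. Thus $c'\sigma_e=c'$ and $c''\sigma_{e+1}=c''$.

\begin{defn}
Let $R$ be even. An $R$-gadget is a wreath action $Y$ of this form, transitive on sites, with ports of both letters, one control of size $R$ and at most one further control, of size $2R$. Apart from the two short distances in each control, every crossing is at distance at least $10R$ along its line from the endpoints and from the other crossings. Finally, $t_\eta=t$ for every site $\eta$ within distance $10R$ of a crossing or a port.
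\end{defn}

We have $M_Y\to K$ as $R\to\infty$, uniformly over $R$-gadgets. Indeed, for $0<|d|<R$ the elements $t$ and $dtd^{-1}$ move disjoint sets of sites. Both have section $t$ on these sets, and sections in $A$ elsewhere, so they commute. Conversely, a short element of $K\setminus A$ moves a site at distance $5R$ from a port. The sections of a short lamp $v\in A$ near the ports record the sums of $v$ on the two sides of each edge of $D$, and these determine $v$.

Two of our gadgets will depend on a length $p$. Letting $p\to\infty$, as seen from a control, gives an infinite action $Y^-$ with one control and ports of one letter. The next lemma holds for these limits too.

\begin{lem}\label{l:full}
Let $K'\le K$ be generated by $t$ and the letters of the ports, and let $N'=K'\cap N$. Given a control of size $e$, the normal closure $\Pi$ of $\kappa=[t,\sigma_et\sigma_e]$ contains:
\begin{enumerate}
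\item[(i)] all even finitary permutations of the sites, with trivial sections;
\item[(ii)] $n^{(\eta)}(n^{-1})^{(\eta')}$ for all $n\in N'$ and $\eta\ne\eta'$;
\item[(iii)] $n^{(\eta)}$ for all $n\in[N',N']$.
\end{enumerate}
\end{lem}

\begin{proof}
The only site moved by both $t$ and $\sigma_et\sigma_e$ is $c'$. As above, the sections cancel, so $\kappa$ is a $3$-cycle with trivial sections whose support contains $c'$ and another point of $C=\{c,c',c''\}$.

Call a set of at least three sites \emph{good} if $\Pi$ contains its alternating group, with trivial sections. A union of two intersecting good sets is good. If $E$ is good and $g$ has the same section at all points of $E$, then $Eg$ is good. Let $E$ be the maximal good set containing the support of $\kappa$. Translating this support by $t^{\pm1}$ shows that $C\subset E$.

For $|d|\le 9R$ the set $Cd$ is good, and it meets $C\sigma_ed$ and $C\sigma_{e+1}d$. Both $\alpha$ and $\beta$ can be reached from $1$ by left multiplications by $\sigma_e$ and $\sigma_{e+1}$, through elements of length at most $2e+2$. Hence $Cs\subset E$ for every generator $s$. The sites where $s$ has an exceptional section (a port, or $t_\eta\ne t$) are fixed by $s$. The rest of $E$ is mapped by $s$ to a good set containing $Cs$. So $E$ is invariant, which proves (i).

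Conjugating a $3$-cycle through a port by the letter $s$ of that port gives (ii) for $n=s$. The elements $n$ satisfying (ii) are closed under conjugation by $t$. They form a subgroup, because on three sites
$$(1,m^{-1},m)(n,n^{-1},1)(m,1,m^{-1})=(nm,(nm)^{-1},1).$$
This proves (ii). The commutator of $(n,n^{-1},1)$ and $(m,1,m^{-1})$ gives (iii).
\end{proof}

Now let $X$ be admissible. Write each $t_x$ as a product of words $dt^{\pm1}d^{-1}$, using the same product along each orbit of $t$. For a gadget $Y$, let $F$ act on $X\times\Omega_Y$ by $(x,\omega)s=(xs,\omega s_x)$. Call this action $XY$, and call $\{x\}\times Y$ a \emph{block}.

\begin{lem}\label{l:compose}
For $R\ge R_0(X)$, $XY$ is an admissible wreath action, and $M_{XY}\to M_X$ as $R\to\infty$. Every word $b\in F$ has a lift of length $O(|b|)$, independent of $Y$, that acts as $b$ on a given block. If $b\in\Pi$, there is a lift, also independent of $Y$, that in addition acts trivially on the other blocks.
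\end{lem}

\begin{proof}
Near a crossing, the word $t_x$ has section $t$ and preserves the distance to the crossings. Elsewhere it fixes the site and has a section in $A$. So $XY$ is a wreath action. Convergence follows from $M_Y\to K$.

By (A1), each generator $s$ is the section at $x$ of a word fixing $x$. This remains true in $M_Y$ for large $R$, which gives the lifts. By (A2), some word acts as $(\alpha\beta)^2$ on the block of $x$ and trivially on the others. Conjugating it, we get the same for the normal closure of $(\alpha\beta)^2$. Since $e$ is even, $\kappa$ is congruent modulo this normal closure to $[t,\alpha t\alpha]$, which acts trivially. This proves the last claim. Admissibility now follows from Lemma~\ref{l:full} with $K'=K$.
\end{proof}

We record two consequences. By (A1), the projection $\Omega_{XY}\to\Omega_Y$ is a $K$-equivariant quasi-isometry, with constants depending only on $X$. Also, we can \emph{rearrange}: finitely many particles of a block can be sent to any positions $(\eta_i,k_i)$ in that block, provided that the sites $\eta_i$ are distinct and the $k_i\in K'$ have the same value of $\chi$. Indeed, apply a power of $t$, and then Lemma~\ref{l:full}, using spare sites for the inverses and the parity. If the sites belong to $Y^-$, the same word works for all large $p$.

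In the three steps below, $M=M_{XY}$ and $y$ denotes a site of $XY$.

\subsection{Proof of Proposition \ref{p:steps} for $i=1$}

Fix $R$, let $W$ be large and put $\ell=W^2$. The gadget has a line of length $p$ without ports, called the \emph{spine}. Near its left end we place $W+1$ crossings, at spacings $10R$. The first belongs to the control of size $R$. Each of the others is exchanged by $t$ with a point of a new line, which extends to distance $\ell+O(1)$ on both sides and ends in two $\alpha$-ports. We do the same at the right end, with the control of size $2R$ and $\beta$-ports. Note that $t^6$ fixes every site of $Y$.

Fix $g\in F$ and a word $b$ representing an element of $(6\Lambda)^{(x)}\subset M_X$. For large $R$, we will show that
\begin{equation}\label{e:step1}
\limsup_{p\to\infty}\ \sup_{u\in V(M)}|\partial_b^{30}u(g)|\le C/W,
\end{equation}
where $C$ depends on $X,b,g,R$ but not on $W$. Choosing $R$, then $W$, then $p$, we obtain a sequence all of whose limits satisfy $\partial_b^{30}u=0$ for every such $b$. By Lemma~\ref{l:speed}(b), these limits lie in $V_1(X)$.

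In $M$, the word $b$ fixes all sites. Its sections $b_y$ are trivial except at sites of the block of $x$ within bounded distance of a port. Let $E$ be the set of these sites near the $\alpha$-ports; the $\beta$-ports are handled in the same way. For $y\in E$, the section $b_y$ is a bounded multiple of $a=2(e_1-e_\alpha)\in[N',N']$, where $K'=\langle t,\alpha\rangle$. By Lemma~\ref{l:add},
\begin{equation}\label{e:split}
\partial_b^{30}u=\sum_y\partial^{30}_{b_y^{(y)}}u,\qquad \partial_{a^{(y)}}u(w)=f_y(\hat yw)
\end{equation}
for some harmonic functions $f_y$. For every $E'\subset E$, the sum $\sum_{y\in E'}f_y(\hat yw)$ is a difference of two values of $u$. Therefore
\begin{equation}\label{e:l1}
\sum_{y\in E}|f_y(\hat yw)|\le4|w|+C'\qquad(w\in F),
\end{equation}
with $C'$ independent of $w$ and $p$.

Let $p\to\infty$ along a subsequence. The $f_y$ converge to harmonic functions of linear growth on $\Omega^-=X\times Y^-\times K'$, which still satisfy \eqref{e:l1}. Write the elements of $K'$ as $(v_0e_1+v_1e_\alpha,d)$ with $d\in\{1,\alpha\}$. Let $T_0,T_1$ be the left translations by $e_1,e_\alpha$. Away from the ports, $v_1$ is constant along the edges of the \emph{sheet} $d=1$, and $v_0$ along the edges of the sheet $d=\alpha$.

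Let $Z_1$ be the sheet $d=\alpha$ together with all points within a fixed distance of the ports, including the positions $\hat yg$ for $y\in E$. Define $Z_0$ symmetrically. Then $T_i$ has displacement at most $k$ on $Z_i$, with $k$ independent of $W$. Also $Z_0\cup Z_1=\Omega^-$.

Let $f$ be harmonic of linear growth and $T_0$-invariant. For each value $v$ of $v_1$, it has a slope $j(v)$ along the spine of the sheet $d=1$. Put $J(f)=\sup_v|j(v)|<\infty$. We claim that
\begin{equation}\label{e:key}
|(T_1-1)^6f|\le CJ(f)/W\qquad\text{on }Z_1.
\end{equation}

Apply Lemma~\ref{l:coin} on $\langle T_0\rangle\backslash\Omega^-$, to $T_1$ and $Z_1$. Stop the walk at depth $r$ along either spine, and call the exit \emph{good} if it is on the sheet $d=1$. The following resistances are computed modulo $T_0$ and $T_1$. From any point near the crossings of the sheet $d=1$, the resistance to $Z_1$ is at most $C(W+\ell/W)\le CW$, since a flow can be divided among the $W$ long lines. By \eqref{e:hit}, the probability of a good exit before hitting $Z_1$ is at most $CW/r$ from such a point. From $Z_1$, the probability of reaching such a point before returning to $Z_1$ is at most $C/\ell$. Applying this after the $i$-th coin step, we get
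$$\PP(\nu=i,\ \text{good exit})\le\frac{C}{Wr}\qquad(i\ge0).$$

Let $\nu'$ be the time spent within distance $k$ of $Z_1$. The part of $\nu'$ between two consecutive coin steps has exponential tails, uniformly in $r$. At the exit, $|v_1|\le C'(1+\nu')$. If the exit is not good, then also $r\le C'\nu'$. Hence $\nu\to\infty$ in probability as $r\to\infty$.

At a good exit, the maximum principle on the half-strip gives $|f|\le CJ(f)r+C'(1+|v_1|)$. At the other exit, $|f|\le C'(1+\nu')$. So Lemma~\ref{l:coin} and Cauchy--Schwarz bound the left side of \eqref{e:key} by
$$\frac{CJ(f)}{W}\sum_i(1+i)^{-3}+C'\sum_i(1+i)^{-2}\,\PP(\nu=i)^{1/2}.$$
The second sum tends to $0$ as $r\to\infty$, which proves \eqref{e:key}. If $J(f)=0$, we may enlarge $Z_1$ to contain any given point, and so $(T_1-1)^6f=0$ everywhere.

We return to $f_y$. By Lemma~\ref{l:coin}, $(T_0-1)^3(T_1-1)^3f_y=0$. Arguing as in Lemma~\ref{l:speed}(b), we see that $(T_0-1)(T_1-1)^3f_y$ is $T_0$-invariant and bounded. Its slopes therefore vanish, and it is annihilated by $(T_1-1)^6$. Thus $f_y^*=(T_1-1)^9f_y$ is $T_0$-invariant.

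Next we show that $\sum_{y\in E}J(f_y^*)\le C$. Let $\gamma$ be a lift of $\alpha\beta$. Choose any values $v_y$. Choose points $\omega_y$ in the block of $x$, with $d=1$, $v_1=v_y$ and $v_0=-v_y$, at distinct sites of the spine that $\gamma$ moves towards infinity. For each $0\le i\le9$, we can rearrange the particles to the positions $T_1^i\omega_y$. By \eqref{e:l1},
$$\sum_{y\in E}|f_y^*(\omega_y\gamma^r)|\le 2^{11}|\gamma|\,r+O(1)\qquad(r\to\infty).$$
Dividing by $r$ gives the claim.

With \eqref{e:key}, this gives $\sum_{y\in E}\sup|(T_1-1)^{15}f_y|\le C/W$, where the suprema are over the points of $Z_0\cap Z_1$. By symmetry the same holds for $T_0$. Translation by $a$ is $T_0^2T_1^{-2}$. Hence the term of $y$ in \eqref{e:split} is a bounded combination of such values of $(T_0-1)^{15}f_y$ and $(T_1-1)^{15}f_y$. This proves \eqref{e:step1}. \qed

\subsection{Proof of Proposition \ref{p:steps} for $i=2$}

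Again put $\ell=W^2$, and let $p$ be even. Now $t$ has a cycle $\Z/p\Z$, called the \emph{tube}, and a separate line passes through each of its points $z$.
\begin{itemize}
\item For $1\le z\le W$, the line extends to distance $\ell+O(1)$ on both sides and ends in $\alpha$-ports. For $1\le z-p/2\le W$ it is the same, with $\beta$-ports.
\item The lines at $z=0$ and $z=p/2$ have length $O(R)$ and no ports. They carry the two controls.
\item All other lines extend to distance $10R$ on both sides and have no ports.
\end{itemize}
We extend $z$ to be constant on lines and on controls. It suffices to prove that, for each fixed $g$ and $s\in\{\alpha,\beta\}$,
\begin{equation}\label{e:step2}
\limsup_{p\to\infty}\ \sup_{u\in V_1(XY)}|u(gs)-u(g)|\le C/W.
\end{equation}
In this step $C$ and $c$ depend only on $X$ and $R$, while $C'$ may also depend on $W$ and $g$.

The word $\gamma=t\alpha t^{-1}\alpha$ moves the tube by one step with trivial sections, and fixes the sites far from the crossings. Conjugating a fixed $3$-cycle by its powers shows that a $3$-cycle through $y$ and two sites near the first control has length at most $C'(1+|z(y)|)$. Consequently all $3$-cycles in a block have length $O(p)$. By the proof of Lemma~\ref{l:full}, so does $n^{(y)}$ for each fixed $n\in N_0$.

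\smallskip\noindent\emph{Splitting into particles.}
Let $u\in V_1(XY)$. Let $q$ be six times the order of $t$ on the sites. Let $H$ be generated by $t^q$ and the groups $(6\Lambda)^{(y)}$. This is a normal subgroup of $M$, contained in $A^{XY}$, and $t^q$ is central modulo the $(6\Lambda)^{(y)}$. By Lemmas~\ref{l:coin} and~\ref{l:speed}(b), $\partial_{t^q}u$ is constant. So $\partial_hu=\xi(h)$ for a homomorphism $\xi\colon H\to\R$.

Extend $\xi$ to $A^{XY}$, and let $\lambda(g)$ be its value on the lamp parts of the sections of $g$. Then $\lambda(g\alpha)=\lambda(g\beta)=\lambda(g)$. Since $t_{yt}=t_y$, the function $\lambda$ is affine along the orbits of $t$, with slope $\xi(gt^qg^{-1})/q\in[-1,1]$. Hence $u'=u-\lambda$ is harmonic and $H$-invariant, and $|u'(g)|\le2|g|$. It suffices to bound $u'(gs)-u'(g)$.

We claim that there are harmonic functions $f_y$ on $\bar\Omega=6A\backslash\Omega_{XY}$ such that
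\begin{equation}\label{e:sum}
u'(g)=\mathrm{const}+\sum_yf_y(\hat yg).
\end{equation}
Fix $y$. By Lemma~\ref{l:add}, $\partial_{n^{(y)}}u'(g)=\varphi_n(\hat yg)$ for $n\in N_0$. The function $\varphi_n$ is invariant under $6\Lambda$ and $qe_1$. Translation by $6e_1$ has bounded displacement modulo $6\Lambda$. By Lemma~\ref{l:coin}, $\varphi_n$ is a polynomial along its orbits. It is also periodic along them, so it descends to $\bar\Omega$.

The group $N_0/6\Lambda$ acts freely on $\bar\Omega$ with finitely many orbits. Choose representatives $\omega_i$, with $K$-coordinates in a set independent of $p$, and put $f^0(n\omega_i)=\varphi_n(\omega_i)$. Then $f^0$ has linear growth, and $f^0(n\omega)-f^0(\omega)=\varphi_n(\omega)$ for all $\omega$. So $\Delta f^0$ is a function on the finite graph $N_0\backslash\bar\Omega$. Its mean is zero, since otherwise $f^0$ would grow linearly in expectation along the walk, contrary to Lemma~\ref{l:speed}(a). Subtracting a function on this finite graph from $f^0$ gives a harmonic function $f_y$.

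The difference $u'(g)-\sum f_y(\hat yg)$ is harmonic and invariant under a subgroup of finite index, so it is constant. This proves \eqref{e:sum}. Moreover, the finite graph has $O(p)$ vertices, and $\Delta f^0=O(p)$ by our bound on word lengths. So the gradient of $f_y$ is $O(p^2)$ at all points whose $K$-coordinate lies in a fixed finite set.

\smallskip\noindent\emph{One particle.}
We treat the particles with $|z(y)|\le p/4$; the others are symmetric. Let $B=X\times Y^-\times K'/(6A\cap K')$, where $K'=\langle t,\alpha\rangle$. The part $|z|\le p/3$ of $B$ is a part of $\bar\Omega$. The graph $B$ consists of $12$ sheets, joined near the ports. A sheet is specified by $d\in\{1,\alpha\}$ and by the value modulo $6$ of the lamp that is constant on it. Each sheet has two ends, $z\to\pm\infty$, and each end is a half-strip. The function $z$ is harmonic on $B$, because its increments are constant along the orbits of $t$. It is constant along the edges labelled $\alpha$ and $\beta$.

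Let $\tilde f_y$ be the harmonic function of linear growth on $B$ with the same flux as $f_y$ through each of the $24$ ends. To construct it, take the required multiple of $z$ on each end and correct by a bounded potential. By Lemma~\ref{l:strip}, the gradient of $f_y-\tilde f_y$ is $O(p^2e^{-cp})$ on $|z|\le0.3p$.

Let $J_y^\pm$ be the largest difference between the slopes of $\tilde f_y$ on two sheets at $\pm\infty$, and put $J_y=J_y^++J_y^-$. By conservation of flux, all $24$ slopes are within $J_y$ of a common value. We claim that for $s\in\{\alpha,\beta\}$,
\begin{equation}\label{e:comb}
|\tilde f_y(\omega s)-\tilde f_y(\omega)|\le J_y\min\big(C/W,\ C'e^{-c|z(\omega)|}\big).
\end{equation}

Subtract a multiple of $z$ and scale, to get a function $f$ with all slopes at most $1$. Its construction as a corrected linear function shows that its gradient is at most $C$. Lemma~\ref{l:strip} on the ends then gives the second bound.

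For the first bound, consider the halves of the long lines. In each sheet $i$, each of these $2W$ halves gives a piece of length $\ell+O(1)$ of the strip $X\times D\times\Z/6\Z$. By Lemma~\ref{l:strip}, the flux through it is $c_0/\ell$ times the drop of $f$ along it, up to $O(1/\ell)$, where $c_0$ is the conductivity of the strip. At their tube ends, $f=U_i+O(W)$ for some constant $U_i$. At a given port, the $12$ pieces meet and their fluxes add up to zero. So the flux through each piece of the sheet $i$ is
$$c_0(\bar U-U_i)/\ell+O(W/\ell),$$
where $\bar U$ is the average of the $U_i$. The total over the $2W$ pieces is $O(1)$, by conservation of flux in that sheet. Since $\ell=W^2$, every piece carries flux $O(1/W)$. By Lemma~\ref{l:strip}, the gradient of $f$ is $O(1/W)$ near the middle of each piece.

Cut all the pieces in the middle, along bounded sets of edges leaving both sides connected. On a component containing a port, $\|\Delta f\|_1=O(1/W)$, so the gradient is $O(1/W)$. On a component containing a tube, $\Delta f=O(1/W)$, and it is supported on boundedly many points for each value of $z$.

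For each such point $\omega'$, take the function whose Laplacian is the unit mass at $\omega'$, with zero flux at $-\infty$ and gradient at most $C$. Apply Lemma~\ref{l:strip} to it on the left of $\omega'$, and to it minus a multiple of $z$ on the right. This shows that its increments along $\alpha$ and $\beta$ are at most $Ce^{-c|z-z(\omega')|}$. By the same lemma, $f$ is the corresponding combination of these functions plus an affine function of $z$. Summing proves \eqref{e:comb}.

\smallskip\noindent\emph{Many particles.}
Let $E$ be a fixed finite set of sites of $XY^-$ in one block. For $y\in E$, choose $k_y,k_y'\in N'$ representing two sheets whose slopes at $+\infty$ differ by $J_y^+$, the slope being larger for $k_y'$. Choose distinct sites $\eta_y$ on the tube with $z>W$.

Rearrange by a word $w$ so that the particles are at $(\eta_y,k_y)$. By Lemma~\ref{l:full}(ii), there is a word $w'$ which puts them at $(\eta_y,k_y')$ and changes the position of only one other particle. We may take that particle to be at a site where $\gamma$ acts trivially. Let $\gamma$ also denote its lift. By \eqref{e:sum},
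$$u'(w'\gamma^r)-u'(w\gamma^r)-u'(w')+u'(w)=r\sum_{y\in E}J_y^++O\Big(\sum_{y\in E}J_y\Big)+o(1),$$
where $o(1)$ refers to $p\to\infty$, and the constant in $O(\cdot)$ is independent of $r$ and $p$. The left side is at most $4|\gamma|r+4|w|+4|w'|$. The same argument applies at $-\infty$. Taking $r$ large and then $p$ large, we get
$$\limsup_{p\to\infty}\sum_{y\in E}J_y\le C,$$
with $C$ independent of $E$ and $W$.

Now use the same argument for a single particle $y$ with $|z(y)|\le p/4$, with a fixed target site and a fixed large $r$. Here $w$ and $w'$ have length at most $C'(1+|z(y)|)$, so $J_y\le C'(1+|z(y)|)$.

Take $E$ to be the sites of a block with $|z|\le L$. Summing \eqref{e:comb} over all particles bounds the left side of \eqref{e:step2} by
$$C/W+C'\sum_{j>L}je^{-cj}.$$
Letting $L\to\infty$ proves \eqref{e:step2}. \qed

\subsection{Proof of Proposition \ref{p:steps} for $i=3$}

Take one line, with an $\alpha$-port at its left end, a $\beta$-port at its right end and one control. On the left half put $t_\eta=e_1+h(\eta)a$, where $a=e_\alpha-e_1$. The function $h$ rises from $0$ to $W$ in unit steps, stays at $W$ for $W^2$ steps, and returns to $0$ in unit steps. Do the same on the right half with $e_\beta-e_1$ in place of $a$. We keep $h=0$ within distance $10R$ of the ports, the control and the midpoint.

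Let $u\in V_2(XY)$. By harmonicity, $u$ is affine along the orbits of $t$. Its slope $\theta(g)=u(gt)-u(g)$ satisfies $|\theta|\le1$ and $\theta(gt)=\theta(g)$.

We first compute $\theta$. Let $q$ be the order of $t$ on the sites, and let $H=M\cap A^{XY}$. For $b=gt^qg^{-1}\in H$, the function $\partial_b^2u$ vanishes on $Hg$. It is right invariant under $\alpha$ and $\beta$, and affine along the orbits of $t$. So if it vanishes on a coset $Hg'=Hg't^q$, it vanishes on the neighbouring cosets. Hence it is zero, and $\partial_bu$ is constant. These constants define a homomorphism on the normal closure of $t^q$, which we extend to $A^{XY}$. We obtain homomorphisms $\xi_y\colon A\to\R$ such that
\begin{equation}\label{e:theta}
\theta(g)=\sum_y\xi_y\big(d_y(g)\,t_{yg}\big),
\end{equation}
where $d_y(g)$ is the $D$-coordinate of $g_y$.

Let $E$ be a set of $O(W)$ sites in one block, and let $d_y\in D$ for $y\in E$. We claim that, for large $W$,
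\begin{equation}\label{e:bump}
(2W-1)\sum_{y\in E}|\xi_y(d_ya)|\le2.
\end{equation}
We may assume that $|E|$ is even. Since $\alpha a=-a$, we may replace $d_y$ by $d_y\alpha$ where needed, so that all $\xi_y(d_ya)\ge0$. Rearrange the particles of $E$ to sites deep inside the left plateau, with sections $d_y$. By Lemma~\ref{l:full}(ii), we can then multiply all these sections on the right by $\alpha$ and change nothing else. Since $(e_1+Wa)-\alpha(e_1+Wa)=(2W-1)a$, this changes \eqref{e:theta} by the left side of \eqref{e:bump}. The claim follows. The same bound holds for $e_\beta-e_1$.

Now replace $g$ by $gs$ in \eqref{e:theta}, where $s\in\{\alpha,\beta\}$. The only terms that change belong to particles near a port or near a place where $h$ varies. There are $O(W)$ of them. Each changes by a bounded multiple of $\xi_y(d_y(g)a)$, or of its analogue on the right. So \eqref{e:bump} gives $|\theta(gs)-\theta(g)|\le C/W$, with $C$ depending only on $X$. Let $R,W\to\infty$. In the limit $\theta$ is constant, so $u$ is a multiple of $\chi$. \qed

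\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We claim the following for $0\le i\le3$. For every admissible $X$, every $r$ and every open set $\mathcal U\supset V_i(X)$ in $\R^F$, there is an admissible $X'$ such that $M_{X'}$ is $r$-close to $M_X$ and $V(M_{X'})\subset\mathcal U$. For $i=0$ take $X'=X$. For $i\ge1$, Proposition~\ref{p:steps} and compactness give an admissible $X_n$ such that $M_{X_n}$ is $r$-close to $M_X$ and $V_{i-1}(X_n)\subset\mathcal U$. Now apply the case $i-1$ to $X_n$.

Let $\mathcal U_j$ be the set of $u$ with $|u(w)-u(t)\chi(w)|<1/j$ for all $|w|\le j$. Start from $M_0=K$ and $r_0=10$. Given $M_{j-1}$ and $r_{j-1}$, the case $i=3$ gives an admissible group $M_j$ that is $r_{j-1}$-close to $M_{j-1}$ and has $V(M_j)\subset\mathcal U_j$. By compactness, if $r_j$ is large then every group $M'$ that is $r_j$-close to $M_j$ has $V(M')\subset\mathcal U_j$. By (A2), $M_j$ has exponential growth. So we can also require that $r_j>r_{j-1}$ and that the ball of radius $r_j/2$ in $M_j$ has at least $r_j^j$ elements.

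The groups $M_j$ converge to a group $G$ that is $r_j$-close to $M_j$ for every $j$. It does not have polynomial growth, so by Gromov's theorem its growth is superpolynomial. The homomorphism $\chi$ factors through $G$ and is harmonic. Finally $V(G)\subset\bigcap_j\mathcal U_j$, which consists of multiples of $\chi$.
\end{proof}

\section{Proof of Theorem \ref{t:second}}

In the last proof we were free to take $r_j$ as large as we like once $M_j$ was chosen. So any property of a finite ball of $M_j$ can be passed on to $G$.

We begin with the speed, using the standard argument for $\Z\wr\Z$ (see \cite{Erschler}). Let $X$ be admissible, and let $b=\prod_xa^{(x)}$ with $a=2(e_1-e_\alpha)$. For $k=|b|$, a step of the walk $P^k$ is, with some fixed probability $\delta>0$, right multiplication by $1$ or $b$ according to a fair coin.

Follow one particle for $n$ steps. Let $\nu_d$ be the number of coin steps made while its $D$-coordinate is $d$. Given everything but the coins, its lamp at $d$ has expected absolute value at least $c\sqrt{\nu_d}$. We have $\sum_d\E\nu_d=\delta n$. Return probabilities on a strip are $O(n^{-1/2})$, so $\sum_d\E\nu_d^2\le Cn^{3/2}$. H\"older's inequality gives $\sum_d\E\sqrt{\nu_d}\ge cn^{3/4}$. The $\ell^1$ norm of the lamps is at most $C|g|$, so $\E|g_{kn}|\ge cn^{3/4}$ in $M_X$. Passing this to $G$ at one large time for each $j$ proves the statement on the speed.

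We turn to $\HF_2$. The harmonic coordinate of one particle on the strip $X\times D$ is a Lipschitz harmonic function $f$ on $M_X$. It is not constant along all edges labelled $\alpha$ and $\beta$, since otherwise it would be affine along the finite orbits of $t$, and so constant. After translating and scaling, $f(1)=0$ and $f(s)=1$ for some $s\in\{\alpha,\beta\}$.

Let $f_n$ be $f$ truncated at $\pm n^{2/3}$. Take $X$ to be the action defining $M_j$, with $n=n_j\ge j$ large and $r_j$ larger still. Copy $f_n$ to the ball of radius $n+1$ in $G$, extend it by zero, and put $u_j=\frac1n\sum_{i<n}P^if_n$. By Azuma's inequality, $u_j(s)-u_j(1)\ge1/2$. Also $\|\Delta u_j\|_\infty\le16n^{-1/3}$.

Let $S'=\{\alpha,\beta,t^{-1}\alpha t,t^{-1}\beta t\}$, and let
$$\delta_j=\sup\{|u_j(gs')-u_j(g)|:g\in G,\ s'\in S'\}\in[1/2,\infty).$$
Translate $u_j$ so that half of this supremum is attained at $g=1$. Divide by $\delta_j$, and subtract an affine function of $\chi$ so that the result $v_j$ vanishes at $1$ and at $t$.

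The function $\theta(g)=v_j(gt)-v_j(g)$ changes by at most $2$ along the edges labelled $\alpha$ and $\beta$. Since $\Delta v_j\to0$ uniformly, it changes by a bounded amount along $t$ as well. Hence $|v_j(g)|\le C|g|^2$. A subsequential limit is a function in $\HF_2(G)$ that is not constant on $\ker\chi$. So $\dim\HF_2(G)\ge3$.

Suppose that $\dim\HF_2(G)<\infty$. By \cite[Theorem 1.3]{MPTY}, all of $\HF_2(G)$ then factors through a virtually nilpotent quotient $Q$. By \cite[Theorem 1.6]{MPTY}, $\dim\HF_k(Q)=\dim\mathcal P^k-\dim\mathcal P^{k-2}$, where $\mathcal P^k$ is the space of polynomials of degree at most $k$ on a nilpotent subgroup of finite index. Since $\dim\HF_1(Q)\le2$, the abelianization of this subgroup has rank at most one. So $Q$ is virtually cyclic, and the same formula gives $\dim\HF_2(Q)\le2$. This contradiction completes the proof. \qed

\begin{thebibliography}{99}

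\bibitem{ABGK} G.~Amir, G.~Blachar, M.~Gerasimova and G.~Kozma, \emph{Lipschitz harmonic functions on vertex-transitive graphs}, arXiv preprint, 2023.

\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma and A.~Yadin, \emph{Minimal growth harmonic functions on lamplighter groups}, New York J. Math. 23 (2017). arXiv:1607.00753.

\bibitem{Erschler} A.~Erschler, \emph{On drift and entropy growth for random walks on groups}, Ann. Probab. 31 (2003).

\bibitem{Grigorchuk} R.~I.~Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem{Kleiner} B.~Kleiner, \emph{A new proof of Gromov's theorem on groups of polynomial growth}, J. Amer. Math. Soc. 23 (2010).

\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

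\bibitem{MPTY} T.~Meyerovitch, I.~Perl, M.~Tointon and A.~Yadin, \emph{Polynomials and harmonic functions on discrete groups}, Trans. Amer. Math. Soc. 369 (2017). arXiv:1505.01175.

\bibitem{MY} T.~Meyerovitch and A.~Yadin, \emph{Harmonic functions of linear growth on solvable groups}, Israel J. Math. 216 (2016). arXiv:1408.6243.

\bibitem{PY} I.~Perl and A.~Yadin, \emph{Polynomially growing harmonic functions on connected groups}, arXiv:1906.04971.

\bibitem{Segal} D.~Segal, \emph{The finite images of finitely generated groups}, Proc. London Math. Soc. 82 (2001).

\bibitem{ST} Y.~Shalom and T.~Tao, \emph{A finitary version of Gromov's polynomial growth theorem}, Geom. Funct. Anal. 20 (2010).

\bibitem{Tointon} M.~C.~H.~Tointon, \emph{Characterisations of algebraic properties of groups in terms of harmonic functions}, Groups Geom. Dyn. 10 (2016).

\bibitem{Wilson} J.~S.~Wilson, \emph{On exponential growth and uniformly exponential growth for groups}, Invent. Math. 155 (2004).

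\end{thebibliography}

\end{document}
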